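\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newcommand{\nc}{\newcommand}
\nc{\bA}{\mathbb A}\nc{\bC}{\mathbb C}\nc{\bQ}{\mathbb Q}\nc{\bZ}{\mathbb Z}
\nc{\cF}{\mathcal F}\nc{\cL}{\mathcal L}\nc{\cO}{\mathcal O}\nc{\cS}{\mathcal S}
\nc{\cV}{\mathcal V}\nc{\cY}{\mathcal Y}
\nc{\g}{\mathfrak g}\nc{\gh}{\widehat{\mathfrak g}}
\nc{\al}{\alpha}\nc{\la}{\lambda}\nc{\La}{\Lambda}\nc{\om}{\omega}
\nc{\sD}{\mathsf D}\nc{\sP}{\mathsf P}
\nc{\Gr}{\mathrm{Gr}}\nc{\Fl}{\mathrm{Fl}}
\nc{\ch}{\operatorname{ch}}\nc{\sgn}{\operatorname{sgn}}
\nc{\ov}{\overline}\nc{\T}{\otimes}
\nc{\conv}{\mathbin{\widetilde\times}}
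\nc{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\begin{document}

\title[Level-restricted fermionic formula]{A geometric proof of the level-restricted fermionic formula and Q-systems in the Verlinde ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We realize every fusion product of Kirillov--Reshetikhin modules by sections of a reflexive sheaf on a convolution diagram of affine Schubert varieties. We deduce the level-restricted fermionic formula conjectured by Hatayama, Kuniba, Okado, Takagi and Yamada. It is proved for every simple Lie algebra as an identity with an alternating sum over the affine Weyl group, and for classical Lie algebras also in its original crystal form. The same sheaves give a proof, in all types, of the Kuniba--Nakanishi--Suzuki conjecture on quantum dimensions of Kirillov--Reshetikhin modules.
\end{abstract}

\maketitle

\section*{Introduction}

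\subsection{}
Let $\g$ be a simple Lie algebra over $\bC$ and let $\nu$ be a finite collection of Kirillov--Reshetikhin modules. Hatayama, Kuniba, Okado, Takagi and Yamada \cite{HKOTY} attached to $\nu$ two sums of products of $q$-binomial coefficients, called fermionic sums. The first, $M(\nu,\la,q)$, is a $q$-analog of a tensor product multiplicity. The second, $M_l(\nu,q)$, is its truncation at level $l$, and comes from the Bethe ansatz for restricted solid-on-solid models \cite{BR, Kun}. They conjectured that these sums equal the generating functions $X$ and $X_l$ of classically restricted and level-restricted paths in a tensor product of crystals.

The first half of this conjecture is well understood. The sum $M$ is a graded multiplicity in the Feigin--Loktev fusion product \cite{FeLo} for every $\g$ (\cite{AK}, \cite{DK}), and $X=M$ holds in all nonexceptional types (\cite{Nao2}, \cite{OSS}).

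The second half was proved in type A by Schilling and Shimozono \cite{SS2}; see \cite{FJKLM} for its relation to fusion products for $\mathfrak{sl}_2$. In other types we know only of special cases, such as the $E_8$ identity of \cite{WP}. To our knowledge, even the specialization $q=1$, which says that $M_l(\nu,1)$ is a Verlinde number, has remained open in general. In this paper we prove the level-restricted formula.

\subsection{}
We use the method of Dumanski \cite{Dum}. He showed that a fusion product can be read off from the zero fiber of a flat family over $\bA^k$, provided that this fiber is cyclic and has no higher cohomology. He applied this to line bundles on convolution diagrams, which covers all Kirillov--Reshetikhin modules when $\g$ is simply laced. For such products an algebraic description was found earlier by Naoi \cite{Nao2}.

If $\g$ is not simply laced, the modules attached to short roots can have fractional level, and line bundles on these diagrams do not reach them. We replace line bundles by reflexive sheaves of rank one.

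\begin{thma}
(Theorem \ref{geometric}) Every fusion product of Kirillov--Reshetikhin modules is dual to the space of sections of a rank one reflexive sheaf on a convolution diagram of affine Schubert varieties. This sheaf has no higher cohomology.
\end{thma}

Now add to $\nu$ more and more factors of level exactly $l$. By Theorem A, the characters converge to a sum of integrable characters of level $l$. The limit can also be computed from the fermionic formula, and comparing the two answers gives our main result.

\begin{thmb}
(Theorem \ref{main}, Corollary \ref{crystal}) Let $\g$ be any simple Lie algebra and let all modules in $\nu$ have level at most $l$. Then
\[
M_l(\nu,q)=\sum_w \sgn(w)\,q^{-d(w\cdot0,0)}\,M(\nu,w\cdot 0,q).
\]
Here $w$ runs over the elements of the level $l$ affine Weyl group with $w\cdot0$ dominant, and $d$ is defined in \eqref{d}. In particular, $M_l(\nu,1)$ is the multiplicity of the unit in the product of these modules in the Verlinde ring. If $\g$ is classical, then $X_l=M_l$.
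\end{thmb}

Theorem \ref{main} also treats an arbitrary final weight of level $l$. As a consequence of Theorem B we get fermionic formulas for vacuum branching functions of all cosets $\gh_k\times\gh_{l-k}/\gh_l$ (Corollary \ref{coset}). For simply laced $\g$ these were predicted in \cite{KKMM}.

Limits of fusion products go back to \cite{FF} and \cite{FoLi}. The computation of the limit of fermionic sums is the one behind the spinon character formula of \cite[Section 5]{HKOTY}. What we add is Theorem A in the missing cases, and the observation that the level-restricted sums can be extracted from this limit by the orthogonality of local Weyl characters.

\subsection{}
The same sheaves settle a second problem. Kuniba, Nakanishi and Suzuki conjectured that quantum dimensions of Kirillov--Reshetikhin modules at a root of unity form a positive, symmetric and unimodal solution of the level-restricted Q-system, followed by a prescribed string of zeros (\cite{Kun}, \cite[Conjecture 14.2]{KNS}). Lee \cite{Lee} lifted this conjecture to the Verlinde ring and proved it for classical $\g$. Gleitz \cite{Gle} proved the original conjecture for $E_6$ and parts of it for $E_7$ and $E_8$. These proofs use explicit decompositions of the modules.

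\begin{thmc}
(Theorem \ref{verlinde}, Corollary \ref{kns}) For every simple $\g$, the Kuniba--Nakanishi--Suzuki conjecture holds, and so does its lift to the Verlinde ring.
\end{thmc}

The proof is uniform in the type. The symmetry is Serre duality on an affine Schubert variety, and the zeros come from Kawamata--Viehweg vanishing.

\subsection{}
Section 1 collects definitions, the results we quote, and the properties of our sheaves. Section 2 contains the proofs of Theorems A and B. Theorem C is proved in Section 3.

\section{Generalities}

\subsection{Notations}
Let $G$ be the simply connected group of $\g$, with representation ring $R(G)$. We write $I$ for the set of Dynkin nodes, $W$ for the Weyl group, $P\supset P^+$ for the weights and dominant weights, $Q^\vee$ for the coroot lattice, $\theta$ for the highest root and $h^\vee$ for the dual Coxeter number. The invariant form with $(\theta|\theta)=2$ identifies the Cartan subalgebra with its dual. Put $t_a=2/(\al_a|\al_a)$, so that $\al_a^\vee=t_a\al_a$ and $\om_a^\vee=t_a\om_a$. The character of the irreducible module $V(\la)$ is $\chi_\la$.

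We fix an integer $l\ge1$ and set $P_l^+=\{\la\in P^+:(\la|\theta)\le l\}$. Let $\gh$ be the untwisted affine algebra and put $q=e^{-\delta}$. Thus \emph{a vector of $t$-degree $k$ in a graded $\g[t]$-module contributes $q^{-k}$ to its character}. For $\la\in P_l^+$ let
\[
\widehat\chi_\la=e^{-l\La_0}\ch V(l\La_0+\la)\in R(G)[[q]].
\]
The translation by $\mu\in Q^\vee$ acts by
\begin{equation}\label{translation}
\tau_\mu(l\La_0+\eta)=l\La_0+\eta+l\mu-\bigl((\eta|\mu)+\tfrac l2|\mu|^2\bigr)\delta .
\end{equation}
For dominant $\mu\in Q^\vee$ we write $\mu=\sum\mu_a\om_a^\vee=\sum\mu_a^\circ\al_a^\vee$. The notation $\mu\to\infty$ means that all $\mu_a$ tend to infinity; then so do all $\mu_a^\circ$. Limits of characters are taken $q$-adically.

Finally, $(q)_n=\prod_{j=1}^n(1-q^j)$, $\qb{p+m}{m}=(q)_{p+m}/(q)_p(q)_m$, and $(q)_\zeta=\prod_a(q)_{\zeta_a}$ for $\zeta=\sum\zeta_a\om_a\in P^+$.

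\subsection{Kirillov--Reshetikhin modules and fusion product}
For $a\in I$ and $m\ge0$, the module $KR_{a,m}$ is the graded $\g[t]$-module generated by a vector $v$ of weight $m\om_a$ with relations
\[
\mathfrak n^+[t]v=0,\qquad t\mathfrak h[t]v=0,\qquad f_b^{\,m\delta_{ab}+1}v=0\ \ (b\in I),\qquad (f_a\T t)v=0 .
\]
It is finite-dimensional \cite{CM}. We call the rational number $m/t_a$ its \emph{level}.

For cyclic graded modules $M_i$ and distinct $c_i\in\bC$, let $M_i(c_i)$ be the twist by $t\mapsto t+c_i$. The fusion product $M_1*\dots*M_k$ is the associated graded of $\bigotimes M_i(c_i)$ for the filtration by $t$-degree that starts from the product of cyclic vectors.

Let $\nu=(\nu^{(a)}_j)_{a\in I,\,j\ge1}$ be a finitely supported array of nonnegative integers. We denote by $F(\nu)$ the fusion product of $\nu_j^{(a)}$ copies of each $KR_{a,j}$. Its highest weight is $\xi=\sum j\nu^{(a)}_j\om_a$. We say that $\nu$ has \emph{level at most $l$} if $\nu_j^{(a)}=0$ for $j>t_al$.

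Here is the criterion from \cite{Dum}. In it, $\cO=\bC[[t]]$ and $G_{\bA^k}(\cO)$ is the Beilinson--Drinfeld current group scheme.

\begin{thm}[{\cite[Theorem 2.1]{Dum}}]\label{criterion}
Let $\cY\to\bA^k$ be proper and equivariant for $G_{\bA^k}(\cO)\rtimes\bC^\times$. Let $\cF$ be an equivariant coherent sheaf on $\cY$, flat over $\bA^k$. Suppose that:
\begin{enumerate}
\item $H^0(\cY_c,\cF_c)^*\simeq M_1(c_1)\boxtimes\dots\boxtimes M_k(c_k)$ whenever the $c_i$ are distinct;
\item $H^0(\cY_0,\cF_0)^*$ is generated by its top weight space, which is a line;
\item $H^{>0}(\cY_c,\cF_c)=0$ for all $c$.
\end{enumerate}
Then $M_1*\dots*M_k\simeq H^0(\cY_0,\cF_0)^*$.
\end{thm}

\subsection{Fermionic sums}
For a finitely supported integer array $m=(m_i^{(a)})_{a\in I,\,i\ge1}$ put
\begin{align*}
p_i^{(a)}&=\sum_j\min(i,j)\,\nu_j^{(a)}-\sum_{b,k}(\al_a|\al_b)\min(t_bi,t_ak)\,m_k^{(b)},\\
c(m)&=\frac12\sum_{a,i,b,k}(\al_a|\al_b)\min(t_bi,t_ak)\,m_i^{(a)}m_k^{(b)}-\sum_{a,i,j}\min(i,j)\,\nu_j^{(a)}m_i^{(a)},
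\end{align*}
and $\operatorname{wt}(m)=\xi-\sum i\,m_i^{(a)}\al_a$. For $\la\in P^+$ define
\[
M(\nu,\la,q)=\sum_m q^{c(m)}\prod_{a,i}\qb{p_i^{(a)}+m_i^{(a)}}{m_i^{(a)}},
\]
where the sum is over $m$ of weight $\la$ with all $m_i^{(a)}\ge0$ and all $p_i^{(a)}\ge0$. If $\nu$ has level at most $l$, the level-restricted sum $M_l(\nu,q)$ of \cite{HKOTY} is the part of $M(\nu,0,q)$ in which $m_i^{(a)}=0$ for $i>t_al$.

\begin{thm}[\cite{AK}, \cite{DK}]\label{unrestricted}
For every $\g$ and $\nu$ one has $\ch F(\nu)=\sum_\la M(\nu,\la,q)\chi_\la$. At $q=1$ this is the character of the corresponding tensor product of Kirillov--Reshetikhin modules over the quantum loop algebra.
\end{thm}

It is convenient to encode the arrays by functions of $x\ge0$:
\[
n(x)=\sum_{j/t_a>x}\nu_j^{(a)}\om_a^\vee,\qquad \beta(x)=\sum_{i/t_a>x}m_i^{(a)}\al_a^\vee,\qquad s=n-\beta,\qquad p(x)=\int_0^xs .
\]
Since $\min(t_bi,t_ak)=t_at_b\min(i/t_a,k/t_b)$, we have
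\begin{equation}\label{integrals}
p_i^{(a)}=\bigl(p(i/t_a)\,|\,\al_a^\vee\bigr),\qquad \operatorname{wt}(m)=p(\infty),\qquad c(m)=\frac12\int_0^\infty\bigl(|s|^2-|n|^2\bigr).
\end{equation}
Also $\sum p_i^{(a)}m_i^{(a)}=\int(s|\beta)$. Replacing $q$ by $q^{-1}$ multiplies $\qb{p+m}{m}$ by $q^{-pm}$. Hence, with the same range of summation as before,
\begin{equation}\label{inverse}
M(\nu,\la,q^{-1})=\sum_m q^{\frac12\int|\beta|^2}\prod_{a,i}\qb{p_i^{(a)}+m_i^{(a)}}{m_i^{(a)}}.
\end{equation}

We need a version of $M_l$ with an arbitrary final weight. Let $\nu$ have level at most $l$. Call an integer array $m$ \emph{$l$-admissible} if
\[
m_i^{(a)}\ge0\ \text{ for } i<t_al,\qquad m_i^{(a)}=0\ \text{ for } i>t_al,\qquad p_i^{(a)}\ge0\ \text{ for all } i.
\]
The entries $m^{(a)}_{t_al}$ may be negative. For $\zeta\in P^+$ put
\[
M_l(\nu,\zeta,q)=\sum_m q^{c(m)}\prod_a\prod_{i<t_al}\qb{p_i^{(a)}+m_i^{(a)}}{m_i^{(a)}},
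\]
summed over $l$-admissible $m$ of weight $\zeta$. By \eqref{integrals}, only finitely many $l$-admissible $m$ have $c(m)$ below a given bound. So this is a well-defined Laurent series.

\begin{lem}\label{zero}
One has $M_l(\nu,0,q)=M_l(\nu,q)$.
\end{lem}
\begin{proof}
Let $m$ be $l$-admissible of weight $0$, so that $p(l)=0$. The binomials with $i=t_al$ in $M_l(\nu,q)$ equal $1$, so we only have to show that $m_{t_al}^{(a)}\ge0$.

Let $s_l$ be the value of $s$ just to the left of $l$, and fix $a$. Inside the interval $(l-1/t_a,l)$ the jumps of $s$ are sums of terms $m_i^{(b)}\al_b^\vee-\nu_i^{(b)}\om_b^\vee$ with $b\ne a$ and $m_i^{(b)}\ge0$. Therefore $(p(x)|\al_a^\vee)$ is concave there. It is nonnegative at the left end and zero at the right end, so $(s_l|\al_a^\vee)\le0$. Thus
\[
\sum_am_{t_al}^{(a)}\al_a^\vee=\sum_a\nu_{t_al}^{(a)}\om_a^\vee-s_l
\]
is dominant. A dominant vector has nonnegative coordinates in the basis of simple coroots.
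\end{proof}

\subsection{Local Weyl modules}
For $\zeta\in P^+$ let $\nu^\zeta$ be the array whose only nonzero entries are $\nu_1^{(a)}=\zeta_a$. Then $F(\nu^\zeta)$ is the local Weyl module of highest weight $\zeta$ (\cite{FoLi}, \cite{Nao1}). Put
\[
\sP_\zeta=\sum_\la M(\nu^\zeta,\la,q^{-1})\chi_\la,\qquad \Pi=\prod_{n\ge1}\det\nolimits_\g(1-q^n\operatorname{Ad})\in R(G)[[q]].
\]
Let $\langle f,g\rangle$ be the coefficient of $\chi_0$ in $fg^*\Pi$, where $*$ dualizes $G$-modules and fixes $q$. By \cite{CI}, $\sP_\zeta$ is a Macdonald polynomial specialized at $t=0$, and BGG reciprocity holds for $\g[t]$. At the level of characters this means that
\begin{equation}\label{orthogonality}
\langle\sP_\zeta,\sP_{\zeta'}\rangle=\delta_{\zeta\zeta'}\,(q)_\zeta .
\end{equation}

\subsection{Demazure operators and bosonic sums}
The group $W_l=W\ltimes(l+h^\vee)Q^\vee$ acts on $P$ by $w\cdot\eta=w(\eta+\rho)-\rho$. The points of $P_l^+$ represent its free orbits. Put
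\begin{equation}\label{d}
d(\eta,\la)=\frac{|\eta+\rho|^2-|\la+\rho|^2}{2(l+h^\vee)}.
\end{equation}
The Weyl--Kac formula reads
\begin{equation}\label{weylkac}
\widehat\chi_\la\,\Pi=\sum_{w\in W_l,\ w\cdot\la\in P^+}\sgn(w)\,q^{d(w\cdot\la,\la)}\chi_{w\cdot\la}.
\end{equation}

Let $\cS$ be the $\bZ[q^{\pm1}]$-span of the $e^{l\La_0+\eta}$, $\eta\in P$. For $f\in\cS$ and $\la\in P_l^+$ define $b_\la(f)\in\bZ[q^{\pm1}]$ by
\[
J(e^{\widehat\rho}f)=\sum_{\la\in P_l^+}b_\la(f)\,J(e^{\widehat\rho+l\La_0+\la}),
\]
where $J$ is antisymmetrization over the affine Weyl group. Explicitly, $b_\la(e^{l\La_0+\eta})$ equals $\sgn(w)q^{-d(\eta,\la)}$ if $\eta=w\cdot\la$, and vanishes if $\eta\notin W_l\cdot\la$. The Demazure operators $\sD_if=(f-e^{-\al_i}s_if)/(1-e^{-\al_i})$, for $i\in I\cup\{0\}$, preserve $\cS$ and satisfy $b_\la\circ\sD_i=b_\la$. We write $\sD_w$ for their composition along a reduced word of $w$.

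The \emph{bosonic sum} is $B_l(\nu,\la,q)=b_\la(e^{l\La_0}\ch F(\nu))$. Since $\chi_\eta=\sD_{w_0}e^\eta$, Theorem \ref{unrestricted} gives
\begin{equation}\label{bosonic}
B_l(\nu,\la,q)=\sum_{w\in W_l,\ w\cdot\la\in P^+}\sgn(w)\,q^{-d(w\cdot\la,\la)}M(\nu,w\cdot\la,q).
\end{equation}

Let $w_\mu$ be the longest element of $W\tau_\mu W$.

\begin{lem}\label{convergence}
For $f\in\cS$ one has $\lim_{\mu\to\infty}e^{-l\La_0}\sD_{w_\mu}f=\sum_{\la\in P_l^+}b_\la(f)\widehat\chi_\la$.
\end{lem}
\begin{proof}
First let $f=\sD_ue^{l\La_0+\la}$ with $\la\in P_l^+$. Then $b_{\la'}(f)=\delta_{\la\la'}$, and $\sD_{w_\mu}f$ is the character of a Demazure submodule $V_w(l\La_0+\la)$ with $w\ge w_\mu$. These submodules exhaust $V(l\La_0+\la)$, so the claim holds for $f$.

It remains to see that such $f$ span $\cS$. Their span is stable under all $\sD_i$. Fix a point $x_0$ with $(x_0|\al_a)>0$ for all $a$ and $(x_0|\theta)<l$. We show by induction on $|\eta-x_0|$ that the span contains $e^\La$, where $\La=l\La_0+\eta$. This is clear if $\La$ is dominant. Otherwise choose $i$ with $\langle\La,\al_i^\vee\rangle<0$. Then $\sD_ie^{s_i\La}$ is the sum of the exponentials along the string from $s_i\La$ to $\La$. All its terms except $e^\La$ have finite part strictly closer to $x_0$, which completes the induction.
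\end{proof}

\subsection{Reflexive sheaves on affine Schubert varieties}
Let $\Gr$ be the affine Grassmannian of the adjoint group and $\cL$ its determinant line bundle. We label the torus fixed points $z_\mu$ by coweights so that the fiber of $\cL^{-1}$ at $z_\mu$ has weight $\mu$. For dominant $\mu$ let $\Gr^\mu=G(\cO)z_\mu$. The stabilizer of $z_\mu$ is connected, with Lie algebra
\[
\mathfrak b^+[[t]]\oplus\bigoplus_{\al>0}\g_{-\al}\T t^{(\al|\mu)}\cO .
\]
The closure $\ov\Gr^\mu$ has dimension $2(\rho|\mu)$. It is normal and Cohen--Macaulay, with rational singularities \cite[Chapter VIII]{Kum}. The complement of $\Gr^\mu$ in it has codimension at least two.

Put $X_a=\ov\Gr^{\om_a^\vee}$. For $m\in\bZ$, the weight $-m\om_a$ is a character of the stabilizer of $z_{\om_a^\vee}$. It defines an equivariant line bundle on the open orbit. Let $\cO_a(m)$ be its direct image on $X_a$. This is a reflexive sheaf of rank one, and $\cO_a(m)\T\cL=\cO_a(m+t_a)$.

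We use two facts about a projective variety $Z$ with canonical singularities and a $\bQ$-Cartier Weil divisor $D$ on it. First, $\cO_Z(D)$ is Cohen--Macaulay \cite[Corollary 5.25]{KM}. Second, if $D-K_Z$ is nef and big, then $H^{>0}(Z,\cO_Z(D))=0$ (Kawamata--Viehweg vanishing, \cite[Theorem 1-2-5]{KMM}).

\begin{prop}\label{one factor}
\begin{enumerate}
\item The canonical sheaf of $X_a$ is $\cL^{-h^\vee}$. The variety $X_a$ has canonical singularities, and all $\cO_a(m)$ are Cohen--Macaulay.
\item $H^{>0}(X_a,\cO_a(m))=0$ for $m>-t_ah^\vee$, and $H^0(X_a,\cO_a(m))=0$ for $m<0$.
\item $H^0(X_a,\cO_a(m))^*\simeq KR_{a,m}$ for $m\ge0$.
\end{enumerate}
\end{prop}
\begin{proof}
For $\mu=\om_a^\vee$, the determinant of the tangent space at $z_\mu$ has weight $-\sum_{\al>0}(\al|\mu)\al=-h^\vee\mu$. So the canonical sheaf agrees with $\cL^{-h^\vee}$ on the open orbit, and hence everywhere. Gorenstein rational singularities are canonical \cite[Corollary 5.24]{KM}. Since $\cL$ is ample, (1) and (2) follow from the two facts above.

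For (3), evaluation at $z_\mu$ is a cyclic vector of $H^0(X_a,\cO_a(m))^*$, and it satisfies the defining relations of $KR_{a,m}$. Conversely, the Lie algebra of the stabilizer is topologically generated by $\mathfrak b^+[[t]]$, $f_a\T t$ and the $f_b$ with $b\neq a$. So the stabilizer acts on $v\in KR_{a,m}$ by the character $m\om_a$. The matrix coefficients $g\mapsto\phi(gv)$ then embed $KR_{a,m}^*$ into the space of sections.
\end{proof}

\subsection{Convolution diagrams}\label{convolution}
Fix pairs $(a_1,m_1),\dots,(a_k,m_k)$ and put $\ell_i=m_i/t_{a_i}$. We consider the convolution diagram and the twisted product of sheaves
\[
Y=X_{a_1}\conv\cdots\conv X_{a_k},\qquad \cF=\cO_{a_1}(m_1)\mathbin{\widetilde\boxtimes}\cdots\mathbin{\widetilde\boxtimes}\cO_{a_k}(m_k).
\]
The sheaves need not be equivariant for the adjoint group, so we form these products using $\widetilde G=(G\times T)/Z(G)$, where $T\subset G$ is a maximal torus. This group has derived group $G$ and connected center. Hence every coweight $\om^\vee_{a_i}$ and every weight $m_i\om_{a_i}$ lifts to it. A choice of lifts embeds $X_{a_i}$ into the affine Grassmannian of $\widetilde G$ and makes $\cO_{a_i}(m_i)$ equivariant for $\widetilde G(\cO)\rtimes\bC^\times$. We always restrict the resulting action to $G(\cO)\rtimes\bC^\times$, and we shift gradings so that cyclic vectors have degree zero.

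Let $\theta_i\colon Y\to\Gr$ be the partial convolution morphisms. The last one, $\theta_k$, maps $Y$ onto $\ov\Gr^{\la}$ with $\la=\sum\om_{a_i}^\vee$, and it is an isomorphism over $\Gr^\la$. For integers $n_i$, the factorization property of $\cL$ gives
\begin{equation}\label{factorization}
\cL^{n_1}\mathbin{\widetilde\boxtimes}\cdots\mathbin{\widetilde\boxtimes}\cL^{n_k}\simeq\bigotimes_{i=1}^k\theta_i^*\cL^{\,n_i-n_{i+1}},\qquad n_{k+1}=0 .
\end{equation}

\begin{prop}\label{vanishing}
If $\ell_1\ge\dots\ge\ell_k\ge0$, then $H^{>0}(Y,\cF)=0$. Moreover, $H^0(Y,\cF)^*$ is generated over $\g[t]$ by its top weight space, which is a line of weight $\sum m_i\om_{a_i}$.
\end{prop}
\begin{proof}
Locally, $Y$ is a product of the $X_{a_i}$ and $\cF$ is an exterior product. So $Y$ is Gorenstein with canonical singularities, and $\cF=\cO_Y(D)$ for a $\bQ$-Cartier Weil divisor $D$. The canonical sheaf of $Y$ is the twisted product of the canonical sheaves of the factors. By \eqref{factorization} and Proposition \ref{one factor},
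\[
D-K_Y\equiv\sum_{i<k}(\ell_i-\ell_{i+1})\,\theta_i^*c_1(\cL)+(\ell_k+h^\vee)\,\theta_k^*c_1(\cL).
\]
This class is nef. It is big because $\theta_k$ is birational onto its image. Kawamata--Viehweg vanishing gives the first claim.

The point $z=\theta_k^{-1}(z_\la)$ has a dense $G(\cO)$-orbit in $Y$. The sheaf $\cF$ is torsion free and is invertible at $z$. So a section that vanishes along the orbit is zero, and evaluation at $z$ is a cyclic vector of the dual space. The group $B^+(\cO)$ fixes $z$ and acts on this vector by the character $\sum m_i\om_{a_i}$. The second claim follows from the PBW theorem.
\end{proof}

\section{Main results}

We begin with Theorem A. A fusion product does not change when the factors are permuted together with their parameters, so the ordering assumption below is no restriction.

\begin{thm}\label{geometric}
If $\ell_1\ge\dots\ge\ell_k\ge0$, then
\[
KR_{a_1,m_1}*\dots*KR_{a_k,m_k}\simeq H^0(Y,\cF)^*,\qquad H^{>0}(Y,\cF)=0 .
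\]
\end{thm}
\begin{proof}
Let $\cY\to\bA^k$ be the global convolution diagram of $X_{a_1},\dots,X_{a_k}$ for the group $\widetilde G$ (see \cite[Section 3.1]{Zhu}). It parametrizes chains of modifications of the trivial bundle on $\bA^1$, where the $i$-th modification is made at $c_i$ and lies in $X_{a_i}$.

The diagram is built one step at a time. The $i$-th step is the bundle with fiber $X_{a_i}$ associated with the $\widetilde G(\cO)$-torsor of trivializations of the previous bundle near $c_i$. Hence the equivariant sheaves $\cO_{a_i}(m_i)$ have a twisted product on $\cY$, which is equivariant for $G_{\bA^k}(\cO)\rtimes\bC^\times$. Locally it is an exterior product on $\bA^k\times\prod X_{a_i}$, so it is flat over $\bA^k$.

We check the conditions of Theorem \ref{criterion}. If the $c_i$ are distinct, the fiber is $\prod X_{a_i}$ with the exterior product sheaf, and (1) follows from Proposition \ref{one factor}. The zero fiber is $(Y,\cF)$, so Proposition \ref{vanishing} gives (2), and also (3) for $c=0$. By semicontinuity (3) holds near $0$, and by dilation it holds everywhere.
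\end{proof}

For the rest of this section $\nu$ has level at most $l$. For dominant $\mu\in Q^\vee$, let $\nu[\mu]$ be obtained from $\nu$ by adding $\mu_a$ to $\nu_{t_al}^{(a)}$ for each $a$. Put
\[
e(\mu)=(\xi|\mu)+\tfrac l2|\mu|^2 .
\]
We compute the limit of $q^{e(\mu)}\ch F(\nu[\mu])$ in two ways.

For a finite-dimensional module $M$ over the Borel subgroup of the affine Kac--Moody group, let $\cV(M)$ be the bundle on the affine flag variety associated with $M^*$. We use the following results from \cite[Chapter VIII]{Kum}.
\begin{itemize}
\item On a Schubert variety, $\sum_j(-1)^j\ch H^j(\ov\Fl^w,\cV(M))^*=\sD_w\ch M$.
\item The spaces $H_j(M)=\varinjlim_wH^j(\ov\Fl^w,\cV(M))^*$ are integrable $\gh$-modules, and a short exact sequence of modules $M$ gives a long exact sequence of them.
\item For one-dimensional $M$ of level $l$ they are given by the Borel--Weil--Bott theorem. If the weight of $M$ is $w\cdot\La$ with $\La$ dominant, then $H_j(M)$ is $V(\La)$ for $j$ equal to the length of $w$, and zero otherwise. If there is no such $\La$, all $H_j(M)$ vanish.
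\end{itemize}

\begin{prop}\label{geometric limit}
One has
\begin{equation}\label{demazure}
q^{e(\mu)}e^{l\La_0}\ch F(\nu[\mu])=\sD_{w_\mu}\bigl(e^{l\La_0}\ch F(\nu)\bigr).
\end{equation}
Consequently,
\[
\lim_{\mu\to\infty}q^{e(\mu)}\ch F(\nu[\mu])=\sum_{\la\in P_l^+}B_l(\nu,\la,q)\,\widehat\chi_\la .
\]
Moreover, every $B_l(\nu,\la,q)$ has nonnegative coefficients.
\end{prop}
\begin{proof}
Let $(Y,\cF)$ realize $F(\nu)$ as in Theorem \ref{geometric}. The new factors have level $l$, which is maximal, so we may put them first. Thus $F(\nu[\mu])$ is realized on $Y_\mu\conv Y$, where $Y_\mu$ is the convolution of $\mu_a$ copies of each $X_a$. We choose the lifts of the new coweights to have sum $\mu$. Let $\theta\colon Y_\mu\to\ov\Gr^\mu$ be the convolution morphism, and let $M=\bC_{l\La_0}\T F(\nu)$. The bundle $\cV(M)$ descends to the affine Grassmannian of $G$.

The projection $Y_\mu\conv Y\to Y_\mu$ is a bundle with fiber $Y$. By Theorem \ref{geometric} and \eqref{factorization}, the derived direct image of our sheaf under it is $\theta^*\cV(M)$, up to a shift of the grading. Next, $R\theta_*\cO=\cO$, because $\theta$ is a birational morphism of varieties with rational singularities. Finally, $\ov\Fl^{w_\mu}\to\ov\Gr^\mu$ is a $G/B^+$-bundle. Applying Theorem \ref{geometric} to $\nu[\mu]$, we obtain
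\begin{equation}\label{induced}
H^0(\ov\Fl^{w_\mu},\cV(M))^*\simeq F(\nu[\mu]),\qquad H^{>0}(\ov\Fl^{w_\mu},\cV(M))=0,
\end{equation}
where the isomorphism holds up to a shift of the grading.

The cyclic vector on the left is the translate by $\tau_\mu$ of the cyclic vector of $M$. Its weight is $\tau_\mu(l\La_0+\xi)$, so by \eqref{translation} the shift is $q^{e(\mu)}$. This proves \eqref{demazure}, and the formula for the limit follows from Lemma \ref{convergence}.

Filter $M$ by one-dimensional modules. The long exact sequences show that each $H_j(M)$ is a finite direct sum of modules $V(\La)$ of level $l$, and that
\[
\sum_j(-1)^j\ch H_j(M)=e^{l\La_0}\sum_\la B_l(\nu,\la,q)\widehat\chi_\la .
\]
The $w_\mu$ are cofinal in the Bruhat order, so $H_j(M)=0$ for $j>0$ by \eqref{induced}. Hence the coefficients of $B_l(\nu,\la,q)$ are multiplicities in $H_0(M)$.
\end{proof}

\begin{prop}\label{fermionic limit}
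One has
\[
\lim_{\mu\to\infty}q^{e(\mu)}\ch F(\nu[\mu])=\sum_{\zeta\in P^+}\frac{M_l(\nu,\zeta,q)}{(q)_\zeta}\,\sP_\zeta ,
\]
and this limit is nonzero.
\end{prop}
\begin{proof}
We apply Theorem \ref{unrestricted} to $\nu[\mu]$ and cut each array $m$ at $x=l$. Define $m'$ and $m''$ by
\[
m'^{(a)}_i=m^{(a)}_i\ \ (i<t_al),\qquad m'^{(a)}_{t_al}=\sum_{i\ge t_al}m_i^{(a)}-\mu_a^\circ,\qquad m''^{(a)}_i=m^{(a)}_{t_al+i}\ \ (i\ge1),
\]
with $m'^{(a)}_i=0$ for $i>t_al$. Let $s$ and $p$ be the functions attached to $(\nu[\mu],m)$.

Passing from $\nu$ to $\nu[\mu]$ adds $\mu$ to $n(x)$ for $x<l$. So on $[0,l)$ the function $s$ is the one attached to $(\nu,m')$. The numbers $p_i^{(a)}$ with $i\le t_al$ are therefore those of $(\nu,m')$, and $\zeta=p(l)$ is the weight of $m'$.

For $y\ge0$ we have $s(l+y)=-\beta''(y)$, where $\beta''$ is attached to $m''$. Hence
\[
p^{(a)}_{t_al+i}=\zeta_a-\int_0^{i/t_a}(\beta''|\al_a^\vee)\qquad(i\ge1).
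\]
This is the number $p_i^{(a)}$ of the pair $(\nu^\zeta,m'')$. The weight of $m$ is also the weight of $m''$ with respect to $\nu^\zeta$.

Since $\int n=\xi$, passing from $\nu$ to $\nu[\mu]$ increases $\frac12\int|n|^2$ by $e(\mu)$. So \eqref{integrals} gives
\begin{equation}\label{exponent}
c(m)+e(\mu)=c(m')+\frac12\int|\beta''|^2,
\end{equation}
where $c(m')$ is computed with respect to $\nu$.

Thus the arrays contributing to $\ch F(\nu[\mu])$ correspond bijectively to the pairs $(m',m'')$ such that $m'$ is $l$-admissible of some weight $\zeta\in P^+$, $m''$ contributes to $\sP_\zeta$, and
\[
m_{t_al}^{(a)}=m'^{(a)}_{t_al}+\mu_a^\circ-\sum_im''^{(a)}_i\ge0\qquad\text{for all }a.
\]
The right side of \eqref{exponent} does not involve $\mu$, and only finitely many pairs make it smaller than a given bound. For each fixed pair, $m_{t_al}^{(a)}\to\infty$ as $\mu\to\infty$. So the last condition eventually holds, and the binomial with index $(a,t_al)$ tends to $1/(q)_{\zeta_a}$. By \eqref{inverse}, the sum over $m''$ gives $\sP_\zeta$. The sum over $m'$ gives $M_l(\nu,\zeta,q)$.

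All terms have nonnegative coefficients, and $m'=0$ is $l$-admissible. So the limit is nonzero.
\end{proof}

\begin{thm}\label{main}
Let $\g$ be any simple Lie algebra and let $\nu$ have level at most $l$. Then
\[
M_l(\nu,q)=B_l(\nu,0,q).
\]
More generally, for every $\zeta\in P_l^+$,
\begin{equation}\label{general}
M_l(\nu,\zeta,q)=\sum_{\la\in P_l^+}M(\nu^\zeta,\la,q^{-1})\,B_l(\nu,\la,q).
\end{equation}
\end{thm}
\begin{proof}
Propositions \ref{geometric limit} and \ref{fermionic limit} give
\[
\sum_{\zeta'\in P^+}\frac{M_l(\nu,\zeta',q)}{(q)_{\zeta'}}\,\sP_{\zeta'}=\sum_{\la\in P_l^+}B_l(\nu,\la,q)\,\widehat\chi_\la .
\]
Pair both sides with $\sP_\zeta$. By \eqref{orthogonality} the left side becomes $M_l(\nu,\zeta,q)$. By \eqref{weylkac},
\[
\langle\widehat\chi_\la,\sP_\zeta\rangle=\sum_{w\cdot\la\in P^+}\sgn(w)\,q^{d(w\cdot\la,\la)}M(\nu^\zeta,w\cdot\la,q^{-1}).
\]
A nonzero term has $w\cdot\la\le\zeta$, so $(w\cdot\la|\theta)\le(\zeta|\theta)\le l$. Then $w\cdot\la\in P_l^+$, which forces $w=1$. This proves \eqref{general}. For the first formula take $\zeta=0$ and use Lemma \ref{zero}.
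\end{proof}

The matrix $M(\nu^\zeta,\la,q^{-1})$ is unitriangular for the dominance order. So \eqref{general} expresses every $B_l(\nu,\la,q)$ through fermionic sums. In type A a formula for arbitrary $\la$ was given in \cite{SS2}.

We now pass to crystals. Let $\g$ be classical, and let $\mathcal B$ be the tensor product of the Kirillov--Reshetikhin crystals \cite{OS} prescribed by $\nu$. Let $D$ be its energy function, normalized to vanish on the element of weight $\xi$. The sum $X(\mathcal B,\la,q)$ is $\sum q^{D(b)}$ over the $b$ of weight $\la$ with $\varepsilon_a(b)=0$ for all $a\in I$. The sum $X_l(\mathcal B,q)$ is the part of $X(\mathcal B,0,q)$ where also $\varepsilon_0(b)\le l$.

\begin{cor}\label{crystal}
If $\g$ is classical and $\nu$ has level at most $l$, then $X_l(\mathcal B,q)=M_l(\nu,q)$.
\end{cor}
\begin{proof}
By \cite[Lemma 7.3]{ST}, $D(e_0b)=D(b)-1$ whenever $\varepsilon_0(b)>l$. With this property of the energy, the bosonic formula of \cite{SS1} states that
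\[
X_l(\mathcal B,q)=\sum_{w\in W_l,\ w\cdot0\in P^+}\sgn(w)\,q^{-d(w\cdot0,0)}X(\mathcal B,w\cdot0,q).
\]
By \cite{OSS}, $X(\mathcal B,\la,q)=M(\nu,\la,q)$ for all $\la$. So the right side is $B_l(\nu,0,q)$, and Theorem \ref{main} applies.
\end{proof}

\begin{cor}\label{coset}
Let $\g$ be any simple Lie algebra and $0<k<l$. Then
\[
\sum_{j\ge0}\bigl[V(k\La_0)\T V((l-k)\La_0):V(l\La_0-j\delta)\bigr]q^j
=\sum_m\frac{q^{c(m)}}{\prod_a(q)_{p^{(a)}_{t_ak}}}\prod_a\prod_{\substack{i<t_al\\ i\ne t_ak}}\qb{p_i^{(a)}+m_i^{(a)}}{m_i^{(a)}}.
\]
Here $c$ and $p$ are computed with $\nu=0$. The sum is over integer arrays $(m_i^{(a)})_{i\le t_al}$ of weight $0$ with all $p_i^{(a)}\ge0$, and with $m_i^{(a)}\ge0$ for $i\ne t_ak,\,t_al$.
\end{cor}
\begin{proof}
Take the array whose only nonzero entries are $\nu^{(a)}_{t_ak}=\mu_a$. Multiply the identity $B_l(\nu,0,q)=M_l(\nu,0,q)$ by $q^{k|\mu|^2/2}$ and let $\mu\to\infty$.

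By \eqref{demazure} at level $k$, the expression $q^{k|\mu|^2/2}e^{k\La_0}\ch F(\nu)$ is the character of a Demazure submodule of $V(k\La_0)$, and these submodules exhaust it. A weight $k\La_0+\eta-j\delta$ of $V(k\La_0)$ has $j\ge|\eta|^2/2k$, so $j-d(\eta,0)\to\infty$ as $|\eta|\to\infty$. Hence the bosonic side converges to $b_0(e^{(l-k)\La_0}\ch V(k\La_0))$. By the Weyl--Kac formula this is the left side of the claim.

On the fermionic side, subtract $\mu_a^\circ$ from $m_{t_ak}^{(a)}$. By \eqref{integrals} this replaces $\nu$ by $0$, preserves all $p_i^{(a)}$, and absorbs the factor $q^{k|\mu|^2/2}$. The binomials with $i=t_ak$ tend to $1/(q)_{p^{(a)}_{t_ak}}$, exactly as in Proposition \ref{fermionic limit}.
\end{proof}

For $\g=\mathfrak{sl}_2$, $k=1$ and $l=2$, the right side is $\sum_nq^{2n^2}/(q)_{2n}$, the vacuum character of the Ising model. Related identities for products of level one characters were obtained in \cite{CF}.

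\begin{rem}
We do not prove $X_l=M_l$ in exceptional types. There its formulation needs Kirillov--Reshetikhin crystals, which we do not construct. By Theorem \ref{main}, it follows from $X=M$ for any family of crystals satisfying the bosonic formula. Twisted affine algebras are not treated here.
\end{rem}

\section{Q-systems in the Verlinde ring}

\subsection{Verlinde ring}
For $\kappa\in P_l^+$ define $x_\kappa\in T$ by
\[
e^\eta(x_\kappa)=\exp\frac{2\pi i\,(\eta|\kappa+\rho)}{l+h^\vee}.
\]
No root takes the value $1$ at $x_\kappa$. The Verlinde ring of level $l$ is the image of $R(G)$ in the ring of functions on the points $x_\kappa$. The images of the $\chi_\la$ with $\la\in P_l^+$ form its standard basis. The \emph{quantum dimension} is the value at $x_0$. It is positive on the standard basis and is invariant under $*$.

At the points $x_\kappa$ we have $\chi_{w\cdot\la}=\sgn(w)\chi_\la$, and characters with a singular highest weight vanish. So \eqref{bosonic} shows that in the Verlinde ring
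\begin{equation}\label{kacwalton}
\ch F(\nu)|_{q=1}=\sum_{\la\in P_l^+}B_l(\nu,\la,1)\,\chi_\la .
\end{equation}
Together with Theorem \ref{main}, this gives the statement about $q=1$ in Theorem B.

\subsection{Kirillov--Reshetikhin classes}
Let $Q_m^{(a)}$ be the class of $KR_{a,m}$ in the Verlinde ring. Let $\sigma_a$ be the function $x_\kappa\mapsto\exp(2\pi i(\om_a^\vee|\kappa))$, and put $d_a=\dim X_a=2(\rho|\om_a^\vee)$.

\begin{thm}\label{verlinde}
For every simple $\g$ and every $a\in I$:
\begin{enumerate}
\item for $0\le m\le t_al$, the class $Q_m^{(a)}$ is a nonzero combination of the standard basis with nonnegative coefficients;
\item $Q^{(a)}_{t_al-m}=\sigma_a\,(Q_m^{(a)})^*$ for $0\le m\le t_al$, and in particular $Q^{(a)}_{t_al}=\sigma_a$;
\item $Q_m^{(a)}=0$ for $t_al<m<t_a(l+h^\vee)$;
\item $Q^{(a)}_{m+t_a(l+h^\vee)}=(-1)^{d_a}\sigma_a\,Q_m^{(a)}$ for $m\ge0$.
\end{enumerate}
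\end{thm}
\begin{proof}
For (1), apply \eqref{kacwalton} to the single module $KR_{a,m}$. The polynomials $B_l(\nu,\la,q)$ have nonnegative coefficients by Proposition \ref{geometric limit}. They are not all zero by Proposition \ref{fermionic limit}.

For the other parts, define for every $m\in\bZ$
\[
Q_m=\sum_j(-1)^j\,[H^j(X_a,\cO_a(m))^*].
\]
By Proposition \ref{one factor}, $Q_m=Q_m^{(a)}$ for $m\ge0$, and
\begin{equation}\label{gap}
Q_m=0\qquad\text{for }-t_ah^\vee<m<0 .
\end{equation}
The sheaf $\cO_a(m)$ is Cohen--Macaulay, and its dual with respect to the canonical sheaf is $\cO_a(-m-t_ah^\vee)$. So Serre duality gives
\begin{equation}\label{serre}
Q_{-m-t_ah^\vee}=(-1)^{d_a}Q_m^* .
\end{equation}

Fix $\kappa\in P_l^+$. The Iwahori orbits in $X_a$ are affine spaces on which $T$ acts linearly, with roots as weights. Hence the only fixed points of $x_\kappa$ on $X_a$ are points $z_\mu$, and they all have $\mu\in\om_a^\vee+Q^\vee$. By the localization theorem \cite{Tho}, after localizing at $x_\kappa$ the class of any equivariant coherent sheaf on $X_a$ is a combination of skyscrapers at these points. On the fiber of $\cL^{-(l+h^\vee)}$ at $z_\mu$, the element $x_\kappa$ acts by
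\[
\exp\bigl(2\pi i(\mu|\kappa+\rho)\bigr)=(-1)^{d_a}\sigma_a(x_\kappa),
\]
and this does not depend on $\mu$. Since $\cO_a(m+t_a(l+h^\vee))=\cO_a(m)\T\cL^{l+h^\vee}$, we get
\begin{equation}\label{period}
Q_{m+t_a(l+h^\vee)}=(-1)^{d_a}\sigma_aQ_m\qquad\text{for all }m\in\bZ .
\end{equation}

This proves (4). Part (3) follows from \eqref{gap} and \eqref{period}. For (2), combine \eqref{period} and \eqref{serre}:
\[
Q_{t_al-m}=(-1)^{d_a}\sigma_aQ_{-m-t_ah^\vee}=\sigma_aQ_m^*. \qedhere
\]
\end{proof}

\subsection{Quantum dimensions}
Let $z_m^{(a)}=Q_m^{(a)}(x_0)$, and let $C_{ab}=(\al_a^\vee|\al_b)$. The characters of Kirillov--Reshetikhin modules satisfy the Q-system \cite{Her}, so for $m\ge1$
\begin{equation}\label{qsystem}
(z_m^{(a)})^2=z_{m-1}^{(a)}z_{m+1}^{(a)}+\prod_{b:\,C_{ab}<0}\ \prod_{j=0}^{|C_{ab}|-1}z^{(b)}_{\lfloor(|C_{ba}|m+j)/|C_{ab}|\rfloor}.
\end{equation}
The next statement is the Kuniba--Nakanishi--Suzuki conjecture.

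\begin{cor}\label{kns}
For every simple $\g$ and every $a\in I$:
\begin{enumerate}
\item $z_m^{(a)}=z^{(a)}_{t_al-m}>0$ for $0\le m\le t_al$, and $z^{(a)}_{t_al}=1$;
\item $z_m^{(a)}<z_{m+1}^{(a)}$ for $0\le m<\lfloor t_al/2\rfloor$;
\item $z_m^{(a)}=0$ for $t_al<m<t_a(l+h^\vee)$.
\end{enumerate}
\end{cor}
\begin{proof}
Parts (1) and (3) are the values at $x_0$ of Theorem \ref{verlinde}, since $\sigma_a(x_0)=1$.

Let $0<m<t_al$. As $|C_{ba}|/|C_{ab}|=t_b/t_a$, the lower indices in the last product of \eqref{qsystem} lie between $0$ and $t_bl$. So this product is positive by (1). Hence the ratios $r_m=z^{(a)}_{m+1}/z^{(a)}_m$ strictly decrease for $0\le m<t_al$. By (1) we also have $r_m\,r_{t_al-1-m}=1$. Therefore $r_m>1$ whenever $m<t_al-1-m$, which gives (2).
\end{proof}

\end{document}
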